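# Measure equivalence of isotropic root graded groups over rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the Borel–Tits theorem and its extensions to rings, abstract isomorphisms of isotropic simple groups are semilinear. We prove that the same conclusion follows from the much weaker hypothesis of measure equivalence. This holds for root graded groups of rank at least two over every countable domain of characteristic zero that is not algebraic over $\mathbb Z$. If the fraction field is finitely generated, these groups are measure equivalence superrigid, and all their free ergodic probability measure preserving actions are orbit equivalence superrigid. Examples include $\mathrm{SL}_n(\mathbb Z[t_1,\dots,t_d])$ and $\mathrm{PSL}_n(\mathbb Q(t_1,\dots,t_d))$ for $n\ge3$, $d\ge1$.

## 1. Introduction

Borel and Tits [BT73] proved that an isotropic simple group over an infinite field, viewed as an abstract group, determines both the field and the algebraic group. Gvozdevsky [Gv] carried this over to root graded groups of rank at least two over commutative rings.

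For lattices in semisimple groups, the corresponding statement is Mostow–Margulis rigidity. Zimmer and Furman showed that much of it survives when isomorphism is weakened to *measure equivalence*. Two countable groups are measure equivalent if, for instance, they are lattices in the same locally compact group, or if they have free probability measure preserving actions with the same orbits. This relation can forget almost everything: all infinite amenable groups form a single class.

The theorems of Zimmer and Furman rely on the ambient locally compact group. For $\mathrm{SL}_3(\mathbb Z[t])$ or $\mathrm{SL}_3(\mathbb Q(t))$ no such group is available. To our knowledge, it was not known whether the measure equivalence class of such a group determines the field. We prove that it does, and that these groups are in fact more rigid than lattices.

The closest earlier results on abstract homomorphisms are the following.

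- Isomorphisms over fields are described in [BT73]. We use the version for buildings, due to Tits [T74].
- Over rings, Chevalley groups are treated in [Bu], twisted Chevalley groups in [BM], and root graded groups in [Gv]. Linear representations of Chevalley groups over rings are studied in [Ra].

The closest results on measure equivalence are the following.

- Measure equivalent higher rank lattices have locally isomorphic ambient groups [Z80]. A group measure equivalent to a lattice in a simple Lie group of higher rank is virtually a lattice in that group [F1, F2].
- A group is *superrigid* if every group measure equivalent to it is virtually isomorphic to it. Known examples include mapping class groups [K1], certain amalgams [K2] and $\mathrm{Out}(F_N)$, $N\ge3$ [GH].
- Bernoulli actions of Kazhdan groups are orbit equivalence superrigid [Po]. This concerns particular actions, whereas our result concerns all actions.

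**Main Theorem, informal version.** *Let $G$ be an absolutely simple adjoint root graded group of rank at least $2$ over a countable domain $R\supseteq\mathbb Z[t]$, and let $E(R)\le\Gamma\le G(R)$. Every measure equivalence between two such groups comes from an isomorphism of fraction fields and an isomorphism of algebraic groups. If the fraction field is finitely generated, then every countable group measure equivalent to $\Gamma$ is virtually isomorphic to $\Gamma$.*

**Example.** *Let $n,n'\ge3$. Let $R,R'$ be countable normal Noetherian domains containing $\mathbb Z[t]$; fields are allowed. Then $\mathrm{SL}_n(R)$ and $\mathrm{SL}_{n'}(R')$ are measure equivalent if and only if $n=n'$ and $R\simeq R'$.*

Several ideas are borrowed. Algebraic hulls of cocycles are due to Zimmer [Z84]. Propagating them along commuting subgroups goes back to Margulis; we follow Bader and Furman [BF]. The plan of turning a coupling into isomorphisms of a countable complex is Kida's [K1], and the passage from self-couplings to arbitrary couplings is Furman's [F1]. The main new step is the proof that unipotent elements have unipotent hulls over the *discrete* ground field.

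Section 2 fixes terminology, and Section 3 states the theorem and outlines the proof. Section 4 contains the algebraic preliminaries. The proof occupies Sections 5–9. Section 10 discusses the hypotheses.

## 2. Definitions, conventions and notation

### Rings and group schemes

Throughout, $R$ and $R'$ are countable integral domains of characteristic zero, with fraction fields $k$ and $k'$.

Let $G$ be an absolutely simple adjoint group scheme over $R$, with Lie algebra $\mathfrak g$. As in [Gv], an *isotropic pinning* of $G$ is a split torus with two properties.

- Its nonzero weights on $\mathfrak g$ form an irreducible, possibly non-reduced, root system $\Phi$. We write $\mathfrak g_\alpha$ for the weight spaces and $G_\alpha$ for the root subgroups.
- For each $\alpha\in\Phi$, some $w_\alpha\in G_\alpha(R)G_{-\alpha}(R)G_\alpha(R)$ conjugates every $G_\beta$ onto $G_{s_\alpha\beta}$.

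Chevalley groups have isotropic pinnings, and so do all isotropic groups over fields. The *elementary subgroup* $E(R)$ is generated by the $G_\alpha(R)$. If $\operatorname{rk}\Phi\ge2$, it is normal in $G(R)$ [PS].

**Definition 2.1.** A group $\Gamma$ is *admissible* if $E(R)\le\Gamma\le G(R)$, where $G$ has an isotropic pinning with $\operatorname{rk}\Phi\ge2$, and $R$ contains an element transcendental over $\mathbb Q$.

Objects attached to a second admissible group $\Gamma'$ carry a prime. Algebraic subgroups of $G$ are always subgroups of the generic fibre $G_k$.

A *semilinear isomorphism* is a map $\theta=\Theta\circ\varphi_*\colon G(k)\to G'(k')$, where $\varphi\colon k\to k'$ is a field isomorphism and $\Theta\colon{}^\varphi G_k\to G'_{k'}$ is an isomorphism of algebraic groups. We denote the set of these maps by $\operatorname{Iso}(G,G')$.

### Parabolic subgroups

A *parabolic* is a proper parabolic $k$-subgroup $P$ of $G$. Its unipotent radical is $U_P$. Parabolics are the simplices of the building of $G$. This is a flag complex whose vertices are the maximal parabolics. Two vertices are *incident* if their intersection is parabolic.

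We call an algebraic group *non-reductive* if its unipotent radical is nontrivial. We use four facts.

**(P1)** For parabolics $P,Q$, the group $(P\cap Q)U_P$ is parabolic, and $P\cap Q$ contains a maximal split torus [BT65, §4]. In particular, if $B$ is a minimal parabolic, every parabolic containing $U_B$ contains $B$.

**(P2)** A non-reductive $k$-subgroup of a connected reductive group lies in a proper parabolic $k$-subgroup [BT71].

**(P3)** A proper algebraic subgroup of $G$ containing some $U_P$ is non-reductive. Indeed, after embedding $k$ in $\mathbb C$, a reductive subgroup is stable under a Cartan involution. That involution takes $U_P$ to the unipotent radical of an opposite parabolic, and the two radicals generate $G$.

**(P4)** In characteristic zero and rank at least $2$, every isomorphism between the buildings of $G$ and $G'$ is induced by a unique semilinear isomorphism [T74, Theorem 5.8].

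### Couplings and cocycles

A *coupling* of countable groups $\Gamma,\Gamma'$ is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$ with commuting measure preserving actions of both groups, each having a fundamental domain of finite measure. The groups are *measure equivalent* if a coupling exists. In that case there is one that is ergodic for $\Gamma\times\Gamma'$ [F1].

The quotient $X=\Omega/\Gamma'$ carries a finite $\Gamma$-invariant measure $\mu$. A choice of fundamental domain gives a cocycle $c\colon\Gamma\times X\to\Gamma'$. A map $f$ from $X$ to a $\Gamma'$-space is *equivariant* if $f(\gamma x)=c(\gamma,x)f(x)$. All maps are measurable, and null sets are ignored.

Two groups are *virtually isomorphic* if they become isomorphic after passing to subgroups of finite index and dividing by finite normal subgroups. Two ergodic actions are *virtually conjugate* if they are induced from actions of finite index subgroups that become conjugate after dividing by finite normal subgroups.

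For induction of cocycles, amenability, the Howe–Moore theorem and property (T) we refer to [Z84]. We often use the following observation. If a cocycle acts on a countable set $\mathcal Z$, then a nonzero invariant function in $L^2(X\times\mathcal Z)$ gives an equivariant map from an invariant set of positive measure to the nonempty finite subsets of $\mathcal Z$. To obtain it, take a superlevel set of the absolute value.

## 3. The main result and an outline of the proof

**Theorem 3.1.** *Let $\Gamma\le G(R)$ and $\Gamma'\le G'(R')$ be admissible groups.*

1. *For every coupling $\Omega$ of $\Gamma$ and $\Gamma'$ there is a map $\Psi\colon\Omega\to\operatorname{Iso}(G,G')$ such that*
$$\Psi(\gamma\gamma'\omega)=\operatorname{Int}(\gamma')\circ\Psi(\omega)\circ\operatorname{Int}(\gamma)^{-1}\qquad(\gamma\in\Gamma,\ \gamma'\in\Gamma').$$
2. *The groups $\Gamma$ and $\Gamma'$ are measure equivalent if and only if $\theta(\Gamma)$ and $\Gamma'$ are commensurable for some $\theta=\Theta\circ\varphi_*\in\operatorname{Iso}(G,G')$. If $R$ and $R'$ are normal and Noetherian, any such $\theta$ satisfies $\varphi(R)=R'$.*
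3. *Suppose that $k$ is finitely generated. Then every countable group measure equivalent to $\Gamma$ is virtually isomorphic to $\Gamma$. If a free ergodic probability measure preserving action of $\Gamma$ is stably orbit equivalent to such an action of any countable group, then the two actions are virtually conjugate.*

A coupling assigns to each subgroup $\Delta\le\Gamma$ and almost every $\omega$ an algebraic subgroup $L_\Delta(\omega)\le G'$, called its hull (Section 5). We want the hulls of parabolics to determine parabolics.

The group $\Gamma$ contains an arithmetic lattice $\Gamma_0$ of higher rank (Section 4). In Section 6 we show that the cocycle, restricted to $\Gamma_0$, is essentially defined over a proper subfield of $k'$.

In Section 7 we show that the hull of a long root subgroup of $\Gamma_0$ is either virtually solvable or all of $G'$. In the second case, the smaller field of definition would spread from $\Gamma_0$ to $\Gamma$, which is impossible. Relative property (T) then improves "solvable" to "unipotent".

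In Section 8 we propagate this along galleries and obtain an isomorphism of buildings for almost every $\omega$. Section 9 deduces the theorem.

## 4. Auxiliary results

In this section $\Gamma\le G(R)$ is admissible.

### An arithmetic subgroup

Put $\Phi_0=\{\alpha\in\Phi:2\alpha\notin\Phi\}$. Let $G_0$ be the simply connected Chevalley group of type $\Phi_0$, with root elements $x_\alpha(\cdot)$.

**Lemma 4.1.** *There are a homomorphism $\iota\colon(G_0)_k\to G_k$ with finite kernel and an integer $N\ge1$ such that $\iota(x_\alpha(Nr))\in G_\alpha(R)$ for all $\alpha\in\Phi_0$ and $r\in R$.*

*Proof.* Let $\alpha\in\Phi_0$. Let $h_\alpha\in\mathfrak g\otimes\mathbb Q$ be the element of the Lie algebra of the torus that acts on $\mathfrak g_\beta$ by $\langle\beta,\alpha^\vee\rangle$. The exponential identifies $\mathfrak g_\alpha$ with $G_\alpha(R)$, so $w_\alpha=\exp(e')\exp(f)\exp(e)$ with $e,e'\in\mathfrak g_\alpha$ and $f\in\mathfrak g_{-\alpha}$.

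The space $\operatorname{Ad}(w_\alpha)\mathfrak g_\beta$ lies in both $\mathfrak g_{s_\alpha\beta}\oplus\mathfrak g_{2s_\alpha\beta}$ and $\bigoplus_{j\in\mathbb Z}\mathfrak g_{\beta+j\alpha}$, hence in $\mathfrak g_{s_\alpha\beta}$. The root spaces generate the simple Lie algebra $\mathfrak g_k$, so $\operatorname{Ad}(w_\alpha)h_\alpha=-h_\alpha$. Equivalently,
$$\operatorname{Ad}(\exp f)(h_\alpha-2e)=-h_\alpha-2e'.$$
The components of weight zero give $[f,e]=h_\alpha$. Thus $(e,h_\alpha,-f)$ is an $\mathfrak{sl}_2$-triple.

Choose such triples for the simple roots $\alpha_i$ of $\Phi_0$. For $i\ne j$, neither $\alpha_j-\alpha_i$ nor its image under $s_{\alpha_i}$ is a weight of $\mathfrak g$. So Serre's relations hold, and we obtain an embedding $\operatorname{Lie}(G_0)_{\mathbb Q}\to\mathfrak g\otimes\mathbb Q$ compatible with the root spaces. Integrate it over $k$, and choose $N$ to clear the denominators of the root vectors. ∎

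By [T76], the elements $x_\alpha(N)$ generate a subgroup of finite index in $G_0(\mathbb Z)$. Fix a torsion-free subgroup $\Gamma_0$ of finite index in it, and identify $\Gamma_0$ with its image in $E(R)$. It is a lattice in the connected Lie group $G_0(\mathbb R)$, and it has property (T).

Call two long roots $\alpha,\alpha'$ *neighbours* in either of these cases:

- their angle is $\pi/3$, in which case we put $\delta=\alpha'-\alpha$;
- they are orthogonal and $\delta=(\alpha'-\alpha)/2$ belongs to $\Phi_0$.

Any two long roots are joined by a chain of neighbours. In type $C$ this uses the second case. In the other types the long roots form an irreducible system of rank at least $2$, and the first case suffices.

For neighbours $\alpha,\alpha'$, the root subgroups of $G_0$ in the $\delta$-string from $\alpha$ to $\alpha'$ commute. Their product $\mathbf V$ is an irreducible module of dimension $2$ or $3$ for the group $\mathrm{SL}_2$ attached to $\delta$. Put
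$$V=\Gamma_0\cap\mathbf V(\mathbb Q),\qquad \Sigma=\Gamma_0\cap\mathrm{SL}_2(\mathbb Q).\tag{4.1}$$
Then $V$ is a lattice in $\mathbf V(\mathbb Q)$, and $\Sigma$ has finite index in $\mathrm{SL}_2(\mathbb Z)$. The pair $(\Sigma\ltimes V,V)$ has relative property (T) [Bur].

### Traces and unipotent radicals

**Lemma 4.2.** *For each subgroup $\Gamma_1\le\Gamma$ of finite index there is a nonconstant $p\in\mathbb Q[Z]$ with $p(R)\subseteq\operatorname{tr}\operatorname{Ad}(\Gamma_1)$.*

*Proof.* Choose $n\ge1$ such that $\Gamma_1$ contains all $n$-th powers. Then it contains $\iota(x_\alpha(nNr)x_{-\alpha}(nN))$ for all $r\in R$. The corresponding matrix in $\mathrm{SL}_2$ has trace $2+n^2N^2r$. The character of a nontrivial representation of $\mathrm{SL}_2$ is a nonconstant polynomial in the trace. ∎

**Lemma 4.3.** *For every parabolic $P$, the group $\Gamma\cap U_P$ is Zariski dense in $U_P$. In particular, $\Gamma$ is Zariski dense in $G$.*

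*Proof.* We use two results of [PS], valid in rank at least $2$. First, the elementary subgroup does not depend on the parabolic used to define it. Second, if $g(Z)\in E(R[1/s][Z])$ and $g(0)=1$, then $g(s^jZ)\in E(R[Z])$ for some $j$ (the dilation lemma).

Let $y\in\operatorname{Lie}(U_P)$. By the first result, $\exp(Zy)\in E(k[Z])$. By the second, $\exp(ry)\in E(R)$ for some $r\ne0$. The Zariski closure of the group generated by this element contains $\exp(ky)$. ∎

## 5. Hulls

In Sections 5–8 we fix a coupling $\Omega$ of admissible groups $\Gamma$ and $\Gamma'$. Every statement has a *mirror version*, obtained by exchanging the two groups.

Let $A\subseteq\Omega$ have positive measure. A pair $(\gamma,\gamma')$ is a *return* of $A$ if $m(A\cap\gamma\gamma'A)>0$. For $\Delta\le\Gamma$, put
$$S_\Delta(A)=\langle\gamma' : (\gamma,\gamma')\text{ is a return of }A\text{ for some }\gamma\in\Delta\rangle\le\Gamma'.$$
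The next lemma holds for couplings of arbitrary countable groups.

**Lemma 5.1.** *The elements of $\Delta$ that occur in returns of $A$ generate a subgroup of finite index in $\Delta$. If $\Delta$ is infinite, so is $S_\Delta(A)$.*

*Proof.* Let $\bar A$ be the image of $A$ in $X$. Its translates by representatives of distinct cosets of the subgroup in question are disjoint. Since $\mu$ is finite, the first claim follows.

For the second, shrink $A$ so that it lies in a fundamental domain for each action. Then
$$\sum_{\gamma\in\Delta}\mu(\bar A\cap\gamma\bar A)=\sum_{\gamma'\in S_\Delta(A)}\sum_{\gamma\in\Delta}m(A\cap\gamma\gamma'A)\le|S_\Delta(A)|\,m(A).$$
If the left side were finite, then $\|\sum_{\gamma\in F}1_{\gamma\bar A}\|_2^2=O(|F|)$ for finite $F\subseteq\Delta$. By Cauchy–Schwarz, this quantity is at least $|F|^2\mu(\bar A)^2/\mu(X)$, a contradiction. ∎

Let $L_\Delta(A)$ be the Zariski closure of $S_\Delta(A)$ in $G'$. Call $A$ *$\Delta$-stable* if $L_\Delta(A_1)=L_\Delta(A)$ for every $A_1\subseteq A$ of positive measure.

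By the descending chain condition, every set of positive measure has a stable subset. So countably many stable sets cover $\Omega$. Stable sets that overlap give the same group. We may therefore define the **hull** of $\Delta$ at $\omega$ by
$$L_\Delta(\omega)=L_\Delta(A),\qquad\omega\in A,\quad A\text{ $\Delta$-stable}.$$
It is an algebraic $k'$-subgroup of $G'$, and there are only countably many of those. The mirror hull is $L'_{\Delta'}(\omega)\le G$. We use only countably many subgroups $\Delta$, and we often omit $\omega$.

A *$\Delta$-section* is a $\Delta$-invariant, $\Gamma'$-equivariant map from a $\Delta\times\Gamma'$-invariant subset of $\Omega$ to a countable $\Gamma'$-set. If a $\Delta$-section is constant on $A$, its value there is fixed by $S_\Delta(A)$.

**Lemma 5.2.** *The following hold almost everywhere.*

(a) *$L_\Delta$ increases with $\Delta$, and $L_{\gamma\Delta\gamma^{-1}}(\gamma\gamma'\omega)=\gamma'L_\Delta(\omega)\gamma'^{-1}$.*

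(b) *If $\Delta$ normalizes $\Delta_1$, then $L_{\Delta_1}$ is a $\Delta$-section, and $L_\Delta$ normalizes $L_{\Delta_1}$.*

(c) *If $\Delta$ is infinite, then $\dim L_\Delta>0$.*

(d) *If $L_\Delta\subseteq H$ for a $k'$-subgroup $H$, then $L'_{\Gamma'\cap H}$ contains the identity component of the Zariski closure of $\Delta$.*

(e) *$L_{E(R)}=G'$.*

*Proof.* Part (a) follows from the definition and implies (b). Part (c) follows from Lemma 5.1.

For (d), take $A$ stable for both $\Delta$ and $\Gamma'\cap H$. Every return $(\gamma,\gamma')$ with $\gamma\in\Delta$ has $\gamma'\in H$, so $\gamma\in L'_{\Gamma'\cap H}(A)$. These $\gamma$ generate a subgroup of finite index in $\Delta$.

The mirror of (d) gives $L_\Gamma=G'$. By (b) and (c), $L_{E(R)}$ is then an infinite normal subgroup of $G'$, which proves (e). ∎

For a $k'$-subgroup $D\le G'$, put $\mathcal Z_D=\Gamma'/(\Gamma'\cap D)$, with base point $o$. Put $Y_D=(\Omega\times\mathcal Z_D)/\Gamma'$. This is a measure preserving $\Gamma$-space over $X$ with countable fibres. Let $A_D\subseteq Y_D$ be the image of $A\times\{o\}$.

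**Lemma 5.3.** *Let $A$ be $\Delta$-stable. If some $\Delta$-invariant $f\in L^2(Y_D)$ does not vanish identically on $A_D$, then $L_\Delta(A)^\circ\subseteq D$.*

*Proof.* The map $\omega\mapsto\{z:|f(\omega,z)|>\varepsilon\}$ is a $\Delta$-section whose values are finite sets. For small $\varepsilon$, we can shrink $A$ so that this section is constant on $A$ and contains $o$. Then a subgroup of finite index in $S_\Delta(A)$ fixes $o$. ∎

**Lemma 5.4.** *Let $V\le\Gamma$ be abelian, and let $Z_1,\dots,Z_n\le V$ generate a subgroup of finite index. Then $L_V^\circ=L_{Z_1}^\circ\cdots L_{Z_n}^\circ$.*

*Proof.* Take $A$ stable for all these groups. Each $L_{Z_i}(A)$ is normal in $L_V(A)$, so their product $D$ is a group. Let $Y=V\cdot A_D\subseteq Y_D$.

Since $S_{Z_i}(A)\subseteq D$, the set $Z_i\cdot A_D$ injects into $X$, and so has finite measure. As $V$ is abelian, $Y$ is a countable union of $Z_i$-invariant sets of finite measure. Hence the orthogonal projection $\pi_i$ of $L^2(Y)$ onto the $Z_i$-invariant functions sends nonzero nonnegative functions to nonzero nonnegative functions.

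The $\pi_i$ commute. So $\pi_1\cdots\pi_n1_{A_D}$ is nonzero, nonnegative and invariant under a subgroup of finite index in $V$. The sum of its finitely many translates is $V$-invariant and nonzero. It does not vanish on $A_D$, because $Y=V\cdot A_D$. Apply Lemma 5.3. ∎

**Lemma 5.5.** *Let $V\trianglelefteq\Delta\le\Gamma$, where $(\Delta,V)$ has relative property (T). Wherever $L_V^\circ$ is solvable, it is unipotent.*

*Proof.* Take $A$ stable for $V$ and $\Delta$. Put $L=L_\Delta(A)$ and $D=[L^\circ,L^\circ]R_u(L)$. The group $J=(\Gamma'\cap L)/(\Gamma'\cap D)$ is virtually abelian. It acts on $Y_D$ on the right, commuting with $\Gamma$.

Since $S_\Delta(A)\subseteq L$, the set $Y=\Delta\cdot A_D\cdot J$ is a principal $J$-bundle over an invariant subset of $X$. Følner sets in $J$ therefore give almost $\Delta$-invariant vectors in $L^2(Y)$. Hence $L^2(Y)$ contains a nonzero $V$-invariant function. After translating it by $\Delta$ and $J$, we may assume that it does not vanish on $A_D$.

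By Lemma 5.3, $L_V(A)^\circ\subseteq D$. Its image in the semisimple group $D/R_u(L)$ is connected, solvable and normal, hence trivial. ∎

## 6. Cocycles of the arithmetic subgroup

The next proposition is a form of Zimmer's cocycle superrigidity for a target that is not locally compact. The method is that of Bader and Furman [BF]; we include a proof of the form we need.

Let $F=\kappa((s))$, where $\kappa$ is a countable field of characteristic zero. A *lattice* in an $F$-vector space means a $\kappa[[s]]$-lattice. The set $\mathcal L$ of lattices in $F^n$ is countable. For an algebraic $F$-group $S$ acting on a variety $W$, we use the following results of [BDL].

- The $S(F)$-orbits in $W(F)$ and in $\operatorname{Prob}(W(F))$ are separated by invariant open sets. Thus an equivariant map from an ergodic space takes its values in one orbit.
- The stabilizer $K$ of a probability measure on $W(F)$ normalizes an $F$-subgroup $S_0$ that fixes the support pointwise, and $K$ is relatively compact modulo $S_0$.

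**Proposition 6.1.** *For every probability measure preserving $\Gamma_0$-space $X$ and every cocycle $c\colon\Gamma_0\times X\to\mathrm{GL}_n(F)$, there is an equivariant map $X\to\mathcal L$.*

*Proof.* A finite sum of lattices is a lattice. So, by exhaustion, it suffices to find a nonzero invariant vector in $L^2(X\times\mathcal L)$. For this we may assume that $X$ is ergodic, and we may replace $X$ by a finite ergodic extension.

After such a replacement, we may assume that $c$ takes values in $H(F)$, where $H$ is connected, and that $c$ is not cohomologous to a cocycle into a proper $F$-subgroup of $H$. Then every equivariant map from $X$ to the $F$-points of an $H$-variety takes values in fixed points.

Let $S$ be an adjoint $F$-simple quotient of $H$, with Lie algebra $\mathfrak s$. Induce the action and the $S(F)$-valued cocycle to $G_0(\mathbb R)$, obtaining a probability space $Y$. By Howe–Moore, every unbounded one-parameter subgroup is ergodic on $Y$. Fix a one-parameter subgroup $\mathbf A$ of the split torus that lies in the kernel of a root.

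**Sublemma A.** *Every $\mathbf A$-equivariant map $\phi\colon Y\to W(F)$, with $W$ an $S$-variety, takes values in fixed points.*

Suppose that $\phi$ is equivariant for an unbounded one-parameter subgroup $U$, and let $U_1$ be a one-parameter subgroup commuting with $U$. For $z\in U_1$, the map $\phi_z(y)=c(z,y)^{-1}\phi(zy)$ is $U$-equivariant. It depends continuously on $z$ for convergence in measure.

Each finite tuple $(\phi_{z_1},\dots,\phi_{z_j})$ takes values in one orbit. Choose a tuple whose algebraic stabilizer is minimal, and write it as $g(y)v$. For any $z$, the values of $g(y)^{-1}\phi_z(y)$ lie in one orbit of the stabilizer of $v$. By minimality, this orbit is a single point $v(z)$.

The map $z\mapsto v(z)$ is continuous, and $W(F)$ is totally disconnected. So this map is constant, and $\phi$ is $U_1$-equivariant.

The group $\mathbf A$ commutes with a root subgroup. In rank at least $2$, any two root subgroups are joined by a chain of commuting ones. Hence $\phi$ is $G_0(\mathbb R)$-equivariant and comes from an equivariant map on $X$. This proves Sublemma A.

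**Sublemma B.** *There is an equivariant map from $X$ to the lattices in $\mathfrak s$.*

The nonzero ultrametric seminorms on $\mathfrak s$, up to scaling, form a compact metrizable space. Since $\mathbf A$ is amenable, there is an $\mathbf A$-equivariant family of probability measures on this space, indexed by $Y$. By ergodicity, we may restrict these measures to the seminorms whose kernel has a fixed dimension $d<\dim\mathfrak s$.

Suppose that $d=0$. The balls of a norm form finitely many homothety classes of lattices. So we obtain probability measures on a countable set, and we select the atoms of largest mass. This gives an equivariant finite set of homothety classes. Since $S$ acts with determinant one, normalizing the volume selects a lattice in each class equivariantly. Their sum is an $\mathbf A$-equivariant lattice.

Suppose that $d>0$. Taking kernels gives an equivariant family of measures on a Grassmannian, lying in one orbit $S(F)/K$. Let $S_0$ be as above. Sublemma A, applied to $S/N_S(S_0)$, shows that $S_0$ is normal in $S$. It is proper because $\mathfrak s$ is irreducible, so it is trivial. Thus $K$ is compact and fixes a lattice. Again we obtain an $\mathbf A$-equivariant lattice.

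In both cases, the indicator function of the graph is an $\mathbf A$-invariant $L^2$-function. By Howe–Moore it is $G_0(\mathbb R)$-invariant. This proves Sublemma B.

Apply Sublemma B to all simple quotients of $H$. In addition, for each $F$-character $\chi$ of $H$, the valuation of $\chi\circ c$ is an integer-valued cocycle, hence a coboundary by property (T). By ergodicity, $c$ is therefore cohomologous to a cocycle into a subgroup $J\le H(F)$ whose image in $H/R_u(H)$ is bounded.

In a suitable basis, $J$ is block upper triangular, and its diagonal blocks preserve lattices $\Lambda^1,\dots,\Lambda^r$. Each element of $J$ preserves $\Lambda_j=\bigoplus_i s^{ij}\Lambda^i$ for all large $j$. So the indicator functions of $X\times\{\Lambda_j\}$ are almost invariant, and property (T) gives an invariant vector. ∎

We return to the coupling $\Omega$. Fix a transcendental $t\in R'$. Fix a subfield $k_0\subset k'$, algebraically closed in $k'$, such that $t$ is a transcendence basis of $k'/k_0$. For $S\le\Gamma'$, let $k_0[S]$ be the $k_0$-span of $\operatorname{Ad}(S)$ in $\operatorname{End}(\mathfrak g'_{k'})=M_n(k')$.

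**Proposition 6.2.** *The space $\Omega$ is covered by countably many sets $A$ with $\dim_{k_0}k_0[S_{\Gamma_0}(A)]<\infty$.*

*Proof.* Let $\mathcal W$ be the countable set of finite-dimensional $k_0$-subspaces of $k'^n$ that span $k'^n$ over $k'$. The matrices preserving a given $W\in\mathcal W$ form a finite-dimensional $k_0$-algebra. So it suffices to construct a $\Gamma_0$-equivariant map $X\to\mathcal W$. By exhaustion, we are free to replace $X$ by invariant subsets of positive measure.

Write $\Gamma'$ as an increasing union of finitely generated groups $\Gamma'_j$. The representation $\bigoplus_jL^2(X\times\Gamma'/\Gamma'_j)$ of $\Gamma_0$ has almost invariant vectors, hence an invariant vector. The stabilizer of a nonempty finite subset of $\Gamma'/\Gamma'_j$ is contained in a finitely generated group. So we may assume that the cocycle takes values in a finitely generated subgroup of $\Gamma'$.

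This subgroup lies in $\mathrm{GL}_n(\mathcal O)$, where $\mathcal O\subset k'$ is the coordinate ring of a smooth affine curve over $k_0$. Let $q$ run over the finitely many points at infinity of the curve, with uniformizers $s_q$. Proposition 6.1 gives equivariant lattices $\Lambda_q(x)$ over the completions. The spaces
$$W_j(x)=\{v\in\mathcal O^n: v\in s_q^{-j}\Lambda_q(x)\text{ for all }q\}$$
are equivariant and finite-dimensional over $k_0$. For large $j$ they contain the standard basis. Take the least $j\ge0$ for which $W_j(x)\in\mathcal W$. ∎

## 7. Hulls of root elements are unipotent

For a long root $\alpha$, let $Z_\alpha=\Gamma_0\cap x_\alpha(\mathbb Q)$. This is an infinite cyclic group. For an algebraic group $H$, let $H^\infty$ be the last term of the derived series of $H^\circ$.

**Lemma 7.1.** *Let $V$ be as in (4.1). Then $L_{\langle v\rangle}^\infty=L_V^\infty$ for every nonzero $v\in V$. Consequently, $M=L_{Z_\alpha}^\infty$ does not depend on the long root $\alpha$.*

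*Proof.* Over an algebraic closure, $L_V^\circ(\omega)$ has finitely many connected normal subgroups $N$ with almost simple quotient. For each of them, let $V_N\subseteq V\otimes\mathbb Q$ be the span of all $v\in V$ with $L_{\langle v\rangle}^\circ(\omega)\subseteq N$. By Lemma 5.4, $V_N$ is a proper subspace.

As a function of $\omega$, the finite set of subspaces $\{V_N\}$ is $\Gamma'$-invariant and $\Sigma$-equivariant. It therefore pushes $\mu$ forward to a finite $\Sigma$-invariant measure on a countable set. Hence each $V_N$ has a finite $\Sigma$-orbit. Subgroups of finite index in $\Sigma$ act irreducibly on $V\otimes\mathbb Q$, so every $V_N$ is zero.

Thus for $v\ne0$ the normal subgroup $L_{\langle v\rangle}^\circ$ lies in no $N$. This means that $L_V^\circ/L_{\langle v\rangle}^\circ$ is solvable, which gives the first claim. The second follows by moving along chains of neighbours. ∎

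**Lemma 7.2.** *$M$ is trivial almost everywhere.*

*Proof.* Each root subgroup $G_\beta(R)$ centralizes some $Z_\alpha$: take for $\alpha$ the highest root in an ordering that makes $\beta$ positive. By Lemmas 5.2(b) and 7.1, $M$ is therefore an $E(R)$-section. So it is normalized by $L_{E(R)}=G'$, and it equals $1$ or $G'$. Suppose that the $E(R)\times\Gamma'$-invariant set $\Omega_1=\{M=G'\}$ has positive measure.

For $\Delta\le\Gamma$, consider the part of $\Omega$ covered by sets $A$ with $\dim_{k_0}k_0[S_\Delta(A)]<\infty$. On this part, repeat the construction of the hull, with $k_0[S_\Delta(A)]$ in place of the Zariski closure. This defines a finite-dimensional algebra $\mathcal B_\Delta(\omega)$, which satisfies the analogue of Lemma 5.2(a). By Proposition 6.2, $\mathcal B_{\Gamma_0}$ is defined everywhere.

Call a finite-dimensional $k_0$-subalgebra of $M_n(k')$ a *form* if it spans $M_n(k')$ over $k'$. We need three properties of forms.

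- A form has zero radical, and its centre is a finite extension of $k_0$ inside $k'$. So it is central simple over $k_0$ of dimension $n^2$, and the traces of its elements lie in $k_0$.
- If $\operatorname{Ad}\gamma'$ normalizes a form $\mathcal B$, then $\operatorname{Ad}\gamma'\in\mathcal B$. Indeed, Skolem–Noether gives $\operatorname{Ad}\gamma'=ab$ with $a\in k'$ and $b\in\mathcal B^\times$. Taking determinants gives $a^n\in k_0$, so $a\in k_0$.
- If $L_\Delta=G'$ and $\mathcal B_\Delta$ is defined, then $\mathcal B_\Delta$ is a form, by Burnside's theorem.

By the second property, $\mathcal B_\Delta$ is defined wherever there is a $\Delta$-section with values in forms.

On $\Omega_1$, both algebras $\mathcal B_{Z_\alpha}\subseteq\mathcal B_{\Gamma_0}$ are forms, so they are equal for every long $\alpha$. As with $M$, it follows that $\mathcal B_{\Gamma_0}$ is an $E(R)$-section on $\Omega_1$. Hence $\mathcal B_{E(R)}$ is defined on a set of positive measure.

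It is a form there by Lemma 5.2(e). It is a $\Gamma$-section because $E(R)\trianglelefteq\Gamma$. So $\mathcal B_\Gamma$ is also defined, and is a form, on a set of positive measure.

Thus, for some $A$, all adjoint traces of $S_\Gamma(A)$ lie in $k_0$. By the mirror of Lemma 5.1, $S_\Gamma(A)$ has finite index in $\Gamma'$. Lemma 4.2 now gives $p(t)\in k_0$ for a nonconstant $p\in\mathbb Q[Z]$. This contradicts the choice of $k_0$. ∎

**Proposition 7.3.** *For every long root $\alpha$, the group $L_{Z_\alpha}^\circ$ is nontrivial and unipotent almost everywhere.*

*Proof.* Choose $V\supseteq Z_\alpha$ as in (4.1). By Lemmas 7.1 and 7.2, $L_V^\circ$ is solvable. By Lemma 5.5, it is unipotent. Now use Lemma 5.2(a) and (c). ∎

## 8. The building is preserved

For algebraic subgroups $H\le G$ and $H'\le G'$, write $L(H)=L_{\Gamma\cap H}(\omega)$ and $L'(H')=L'_{\Gamma'\cap H'}(\omega)$.

Call a minimal parabolic $B$ *good* if, for almost every $\omega$, the group $L(P)$ is non-reductive for all parabolics $P\supseteq B$. By Lemma 5.2(a), the $\Gamma$-conjugates of a good $B$ are good.

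**Lemma 8.1.** *A good minimal parabolic exists.*

*Proof.* Choose $B$ inside the parabolic defined by the positive roots of $\Phi$, and let $\alpha$ be the highest root. Then $G_\alpha$ is a commutative normal subgroup of $U_B$.

Consider the elements $u\in\Gamma\cap G_\alpha$ for which $L_{\langle u\rangle}^\circ$ is unipotent almost everywhere. They form a group by Lemma 5.4. This group is nontrivial by Proposition 7.3, and it is normal in the nilpotent group $\Gamma\cap U_B$. So it contains an element $z\ne1$ that is central in $\Gamma\cap U_B$. By Lemma 4.3, $z$ is central in $U_B$.

Let $P\supseteq B$. Then $z\in P$ centralizes $U_P$. Since $G$ is adjoint and simple, $P/U_P$ acts faithfully on $U_P/[U_P,U_P]$. Hence $z\in U_P$. Lemma 5.2(b) gives
$$L_{\langle z\rangle}\trianglelefteq L(U_P)\trianglelefteq L(P).$$
The first group is non-reductive, so the other two are as well. ∎

**Lemma 8.2.** *Almost everywhere, $L(P)\ne G'$ for every parabolic $P$.*

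*Proof.* Suppose that $L(B)\ne G'$ for a minimal parabolic $B$, and let $P\supseteq B$. Then $L(U_P)\subseteq L(B)$ is a proper subgroup of positive dimension. It is normalized by $L(P)$, so $L(P)\ne G'$. Therefore $L(B_1)\ne G'$ for every minimal $B_1\subseteq P$.

In rank at least $2$, adjacent chambers lie in a common proper parabolic. Start from Lemma 8.1 and proceed along galleries. ∎

**Lemma 8.3.** *Let $P\le G$ and $Y\le G'$ be parabolics with $L(P)\subseteq Y$. Then $L'(Y)$ lies in some parabolic, and every parabolic containing $L'(Y)$ contains $P$.*

*Proof.* By Lemmas 5.2(d) and 4.3, $L'(Y)$ contains $U_B$ for every minimal parabolic $B\subseteq P$. It is a proper subgroup by the mirror of Lemma 8.2. So (P3) and (P2) place it in a parabolic. By (P1), any such parabolic contains all these $B$, and they generate $P$. ∎

Suppose that $P$ is maximal and $L(P)$ is non-reductive. Choose a maximal parabolic $Y\supseteq L(P)$. By Lemma 8.3, $P$ is the only parabolic containing $L'(Y)$. By the mirror of that lemma, $Y$ is then the only parabolic containing $L(P)$. We put $f_\omega(P)=Y$.

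This is an injective, partially defined map between the vertex sets of the two buildings. It satisfies
$$L(P)\subseteq f_\omega(P),\qquad L'(f_\omega(P))\subseteq P.\tag{8.1}$$

**Lemma 8.4.** *If $B$ is good, then $f_\omega$ sends the vertices of $B$ to pairwise incident vertices.*

*Proof.* Let $P_1\ne P_2$ be vertices of $B$. Put $Q=P_1\cap P_2$ and $Y_i=f_\omega(P_i)$, so that $L(Q)\subseteq Y_1\cap Y_2$.

Let $Y$ be any maximal parabolic containing $L(Q)$. By Lemma 8.3, $L'(Y)\subseteq P_i$ for some $i$. The mirror of that lemma then gives $Y=Y_i$. So $Y_1$ and $Y_2$ are the only maximal parabolics containing $L(Q)$.

Assume that $Y_1\cap Y_2$ is not parabolic. Then $L(Q)$ lies in no parabolic strictly contained in $Y_1$. By (P1), $(Y_1\cap Y_2)U_{Y_1}=Y_1$.

Define $Y_1$ and $Y_2$ by cocharacters $\lambda_1,\lambda_2$ of a common maximal split torus. The last equality says that $\lambda_2$ is nonnegative, hence zero, on the roots annihilated by $\lambda_1$. These roots span a hyperplane, so the two cocharacters are proportional. As $Y_1\ne Y_2$, the parabolics are opposite, and $Y_1\cap Y_2$ is a Levi subgroup of $Y_1$.

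But $L(Q)$ is non-reductive. By (P2) it lies in a proper parabolic of this Levi subgroup, hence in a parabolic strictly contained in $Y_1$. This is a contradiction. ∎

**Lemma 8.5.** *Every minimal parabolic is good.*

*Proof.* Let $B$ be good, and let $B_1$ be adjacent to it along the panel $Q$. It suffices to show that $B_1$ is good.

Let $Q'$ be the intersection of the $f_\omega(P)$ over the vertices $P$ of $Q$. For $\gamma\in\Gamma\cap Q$, let $B'_\gamma$ be the corresponding intersection over the vertices of the good chamber $\gamma B\gamma^{-1}$. By Lemma 8.4, $B'_\gamma\subseteq Q'$ are parabolics. Hence $U_{Q'}\subseteq B'_\gamma$, and (8.1) gives
$$L'(U_{Q'})\subseteq\bigcap_{\gamma\in\Gamma\cap Q}\gamma B\gamma^{-1}.$$

By Lemma 4.3, the Zariski closure of $\Gamma\cap Q$ contains the unipotent radicals of all minimal parabolics in $Q$. Their $k$-points generate a group that is transitive on these minimal parabolics. So the intersection above lies in $B_1$.

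The mirrors of Lemmas 5.2(d) and 4.3 now give $U_{Q'}\subseteq L(B_1)$. By Lemma 8.2 and (P3), $L(P)$ is non-reductive for every $P\supseteq B_1$. ∎

**Proposition 8.6.** *For almost every $\omega$, the map $f_\omega$ is an isomorphism of buildings, and*
$$f_{\gamma\gamma'\omega}(\gamma P\gamma^{-1})=\gamma'f_\omega(P)\gamma'^{-1}.$$

*Proof.* By Lemmas 8.5 and 8.4, $f_\omega$ is defined on all vertices and preserves incidence. The same holds for the mirror map. By (8.1), the two maps are inverse to each other. The formula follows from Lemma 5.2(a). ∎

## 9. Proof of Theorem 3.1

### Item (1)

By Proposition 8.6 and (P4), $f_\omega$ is induced by a unique $\Psi(\omega)\in\operatorname{Iso}(G,G')$. Uniqueness gives the required equivariance. For $g\in G(k)$, the element $\Psi(\omega)(g)$ is the unique element of the countable group $G'(k')$ that acts on the building as $f_\omega gf_\omega^{-1}$. So it depends measurably on $\omega$. ∎

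### Item (2)

Commensurable groups are measure equivalent. Conversely, take an ergodic coupling, and let $\varphi_\omega$ be the field isomorphism of $\Psi(\omega)$. It is determined by the formula
$$\varphi_\omega(\operatorname{tr}\operatorname{Ad}g)=\operatorname{tr}\operatorname{Ad}\Psi(\omega)(g),$$
because these traces generate $k$ by Lemma 4.2. So $\varphi_\omega$ is measurable and $\Gamma\times\Gamma'$-invariant, hence constant.

It follows that $\Psi$ takes countably many values, and some fibre $A=\Psi^{-1}(\theta)$ has positive measure. Every return $(\gamma,\gamma')$ of $A$ satisfies $\gamma'=\theta(\gamma)$. By Lemma 5.1 and its mirror, $\theta(\Gamma)\cap\Gamma'$ has finite index in both groups.

Now let $R,R'$ be normal and Noetherian, and let $\theta(\Gamma)$ be commensurable with $\Gamma'$. Lemma 4.2 gives a nonconstant $p\in\mathbb Q[Z]$ with $p(\varphi(R))\subseteq R'$.

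Let $v$ be a discrete valuation of $k'$ that is nonnegative on $R'$. If $v(\varphi(r))<0$ for some $r\in R$, then $v(p(\varphi(r)^j))<0$ for large $j$, which is impossible. Since $R'$ is an intersection of discrete valuation rings, $\varphi(R)\subseteq R'$. Equality follows by symmetry. ∎

### Item (3)

We use Furman's construction [F1] in the following form; see [K2, Theorem 3.5] or [BFS, Theorem 2.6].

> Let $\Gamma\le\mathcal G$ be countable groups such that every nontrivial element of $\mathcal G$ has infinitely many $\Gamma$-conjugates. Suppose that every coupling of $\Gamma$ with itself admits a $\Gamma\times\Gamma$-equivariant map to $\mathcal G$. Then for every coupling $\Omega$ of $\Gamma$ with a countable group $\Lambda$ there are a homomorphism $\rho\colon\Lambda\to\mathcal G$ and a map $\Psi\colon\Omega\to\mathcal G$ with $\Psi(\gamma\lambda\omega)=\rho(\lambda)\Psi(\omega)\gamma^{-1}$.

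Take $\mathcal G=\operatorname{Iso}(G,G)$, with $\Gamma$ embedded by inner automorphisms. This group is countable because $k$ is finitely generated. Item (1) gives the hypothesis on self-couplings.

Suppose that $\theta\in\mathcal G$ has finitely many $\Gamma$-conjugates. Then $\theta$ fixes a subgroup of finite index in $\Gamma$ pointwise. By Lemma 4.3, it preserves every $U_P(k)$. So it acts trivially on the building, and $\theta=1$.

We thus obtain $\rho$ and $\Psi$. After conjugating $\rho$ and translating $\Psi$, we may assume that $A=\Psi^{-1}(1)$ has positive measure. Its $\Gamma$-translates are disjoint, so $m(A)<\infty$. The set $A$ is invariant under $\ker\rho$, and $\Lambda$ acts with a fundamental domain. Hence $\ker\rho$ is finite.

Every return $(\gamma,\lambda)$ of $A$ satisfies $\gamma=\rho(\lambda)$. By Lemma 5.1, $\Lambda_1=\rho^{-1}(\Gamma)$ has finite index in $\Lambda$, and $\rho(\Lambda_1)$ has finite index in $\Gamma$. So $\Lambda$ is virtually isomorphic to $\Gamma$.

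Finally, a stable orbit equivalence of free ergodic actions gives an ergodic coupling for which the two actions are $\Gamma\curvearrowright\Omega/\Lambda$ and $\Lambda\curvearrowright\Omega/\Gamma$ [F2, §3]. The group $\Lambda_1$ acts on $A$ by $\omega\mapsto\rho(\lambda)\lambda\omega$. By ergodicity, the $\Gamma\times\Lambda$-translates of $A$ cover $\Omega$. Hence $\Omega/\Gamma$ is induced from $\Lambda_1\curvearrowright A$, and $\Omega/\Lambda$ is induced from $\rho(\Lambda_1)\curvearrowright A/\ker\rho$. This is a virtual conjugacy. ∎

## 10. Comments on the assumptions

The transcendental element cannot be dropped. The group $\mathrm{SL}_3(\mathbb Z)$ is measure equivalent to the cocompact lattices of $\mathrm{SL}_3(\mathbb R)$, and it is virtually isomorphic to none of them. In the proof, transcendence is used only to exclude the case $M=G'$ in Lemma 7.2.

An abstract isomorphism $\theta_0\colon\Gamma\to\Gamma'$ makes $\Gamma'$ into a coupling, with the action $\omega\mapsto\gamma'\omega\theta_0(\gamma)^{-1}$. Then $\Psi(1)$ extends $\theta_0$. So, for admissible groups, Theorem 3.1 contains the isomorphism theorem of [Gv] at the level of fraction fields. It does not need $2$ or $3$ to be invertible, nor the additional conditions imposed there on the pinning.

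We do not treat rings of positive characteristic, rings with zero divisors, or groups of rank at most one.
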